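\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{R}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\n}{\nabla}
\newcommand{\e}{\epsilon}
\newcommand{\Hor}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\Lie}{\mathcal L}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}

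\title[The regularity of the metric at a compact Cauchy horizon]{The regularity of the spacetime metric at a compact Cauchy horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known rigidity theorems for compact Cauchy horizons in vacuum require an extension of class $C^\infty$, whereas strong cosmic censorship is meant to exclude extensions of class $C^2$.
We prove that if a smooth globally hyperbolic vacuum spacetime has a $C^2$ extension with a compact Cauchy horizon, then its metric is smooth up to the horizon.
This holds in every spacetime dimension $n+1\geq 3$.
We assume no symmetry, nothing about the generators and no field equations beyond the horizon.
It follows that the spacetime has a Killing vector field.
Vacuum spacetimes without symmetry are therefore $C^2$-inextendible across compact Cauchy horizons.
\end{abstract}

\maketitle
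\tableofcontents

\section{Introduction}

Moncrief and Isenberg proposed in \cite{MI1983} that a vacuum spacetime can only have a compact Cauchy horizon if it has a Killing vector field.
Symmetry is exceptional, so this would confirm the strong cosmic censorship conjecture as far as compact horizons are concerned.
They proved their claim for real analytic metrics and closed generators.
By the work of Petersen \cite{P2021a}, Petersen--R\'acz \cite{PR2023} and Bustamante--Reiris \cite{BR2021}, it is now known for smooth metrics, provided that one generator is incomplete.

All of these results assume that the metric is infinitely differentiable \emph{at the horizon}, and the Killing vector field is built from its Taylor series there.
This does not match the conjecture they are meant to support.
Strong cosmic censorship takes smooth initial data, but in its classical form it forbids every extension of class $C^2$, see e.g.\ \cite{R2009}.
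The possibility has thus remained that a spacetime without symmetry ends at a compact Cauchy horizon where the curvature is continuous, while some derivative of the curvature blows up.

Our first result shows that Einstein's equation rules out this intermediate behavior:

\begin{thm}\label{thm: informal}
If a smooth globally hyperbolic vacuum spacetime has a $C^2$ extension with a compact Cauchy horizon, then its metric is smooth up to the horizon.
\end{thm}

\begin{cor}\label{cor: informal}
Every such spacetime has a non-trivial Killing vector field.
\end{cor}

\noindent
The precise statements are Theorem \ref{thm: smoothness} and Theorem \ref{thm: symmetry}.
They give the compact horizon case of strong cosmic censorship in its $C^2$ formulation:

\begin{cor}\label{cor: censorship}
Let $(M,g)$ be the maximal globally hyperbolic development of smooth vacuum data on a connected manifold $\Sigma$.
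Assume that $(M,g)$ has no non-trivial Killing vector field, or that $\Sigma$ has no circle action without fixed points.
Then $(M,g)$ has no $C^2$ extension with a compact Cauchy horizon.
\end{cor}

\noindent
The first condition is known to be generic in several classes of data, including constant mean curvature data on closed $3$-manifolds \cite{BCS2005}.
The second holds for example for every closed hyperbolic manifold.

\begin{example}\label{ex: Misner}
On $(-1,1)_t\times T^2_{x,y}$, consider the metrics
\[
	g=2\,\md t\,\md x+\big(t+h(t)\big)\md x^2+\md y^2 .
\]
For both choices of $h$ below, $\{t>0\}$ is smooth and globally hyperbolic, $g$ is of class $C^2$ and $\{t=0\}$ is a compact Cauchy horizon.
If $h(t)=|t|^{5/2}$, then the derivative of the curvature blows up at the horizon.
Theorem \ref{thm: informal} is therefore false without the vacuum equation.
If $h(t)=\max(-t,0)^{5/2}$, then $\{t>0\}$ is the flat Misner spacetime, but $g$ is not $C^3$.
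The conclusion of Theorem \ref{thm: informal} is therefore necessarily one-sided.
\end{example}

\begin{remark}
We prove nothing about non-compact horizons, or about extensions rougher than $C^2$.
\end{remark}

\subsection{Extensions with a compact Cauchy horizon}

Let $(M,g)$ be a smooth globally hyperbolic spacetime of dimension $n+1\geq 3$ and signature $(-,+,\dots,+)$, with a smooth connected spacelike Cauchy hypersurface $\Sigma$.

\begin{definition}\label{def: extension}
A \emph{$C^2$ extension with a compact Cauchy horizon} consists of a smooth manifold $N$ of dimension $n+1$, a time-oriented Lorentzian metric of class $C^2$ on $N$, and an isometric embedding $M\hookrightarrow N$ of class $C^3$ which preserves the time orientation, such that
\begin{itemize}
	\item $\Sigma$ is closed and acausal in $N$, and $M=D(\Sigma)$,
	\item the future Cauchy horizon $\Hor:=H^+(\Sigma)$ is non-empty and compact.
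\end{itemize}
\end{definition}

\noindent
The metric on $N$ is also denoted by $g$.
Past horizons are covered by reversing the time orientation.

\begin{assumption}\label{ass: main}
From now on, $\Ric=0$ on $M$, and $N$ is a $C^2$ extension of $M$ with a compact Cauchy horizon $\Hor$.
\end{assumption}

\subsection{Main results}

\begin{thm}[Smoothness at the horizon]\label{thm: smoothness}
Under Assumption \ref{ass: main}, $\Hor$ is a totally geodesic lightlike hypersurface of class $C^3$ in $N$.
The smooth structure of $M$ extends to a smooth structure on the manifold with boundary $M\cup\Hor$, which is $C^3$-compatible with that of $N$, and in which $g$ is a smooth Lorentzian metric up to the boundary.
\end{thm}

\begin{thm}[Existence of a symmetry]\label{thm: symmetry}
Under Assumption \ref{ass: main}, there is a Killing vector field $W$ on $M\cup\Hor$, smooth in the above structure, such that $W|_\Hor$ is nowhere vanishing, lightlike and tangent to $\Hor$.
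Moreover, $\Sigma$ is compact and admits a smooth circle action without fixed points.
\end{thm}

\noindent
Corollary \ref{cor: censorship} is an immediate consequence of Theorem \ref{thm: symmetry}.

\subsubsection{Motivating the proof}

The heart of the paper is Theorem \ref{thm: bounded}, which says that all covariant derivatives of the curvature tensor $\Rm$ stay bounded at $\Hor$.
A priori we only control $\Rm$ itself, and no gauge is available which is both smooth in $M$ and regular at $\Hor$.
We therefore estimate the tensors $\n^k\Rm$ directly.

Let $t$ be a defining function for $\Hor$.
We measure tensors in a norm which contracts along future directed causal curves.
Differentiating this norm then produces terms of a good sign in the energy estimate, and $\n^k\Rm$ grows at a rate which is \emph{independent of $k$}.
Interpolation turns this into pointwise information: a derivative along the generators is almost free, and a spacelike derivative tangent to the level sets of $t$ costs roughly $t^{-\delta}$.
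At first we can only take $\delta=\frac12$, which is exactly the borderline for the wave equation.
However, the resulting estimate shows that one curvature component decays, and this allows us to repeat the argument with $\delta=\frac25$.
A transport equation along the generators then shows that \emph{any} derivative costs at most $t^{-9/10}$.
Since an integration across the level sets gains a full power of $t$, all derivatives are bounded.

\subsubsection{Relation to earlier results}

Killing vector fields at compact Cauchy horizons were constructed for analytic metrics in \cite{MI1983,MI2020}, for smooth metrics with closed generators in \cite{FRW1999}, and for smooth metrics with constant non-zero surface gravity in \cite{P2021a,PR2023,P2021b}.
That the surface gravity of a smooth compact horizon can be made constant is proven in \cite{BR2021,GM2022} if a generator is incomplete, and in \cite{HM2025} in general.
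We do not need to assume incompleteness, since Lemma \ref{le: generators} shows it to be automatic.
To our knowledge, Theorem \ref{thm: smoothness} is new even if one assumes both incompleteness and an extension of class $C^k$ for some large finite $k$.
Once it is proven, we obtain the Killing vector field from \cite{P2021a,PR2023}.

Theorem \ref{thm: smoothness} should not be confused with the theorem of Larsson \cite{L2015} and Minguzzi \cite{M2015}, which says that the \emph{hypersurface} $\Hor$ is as regular as the metric.
The metric is at least $C^3$ in these papers, so we include a proof for $C^2$ metrics.
It follows the strategy of \cite{M2015}, which in turn builds on \cite{CDGH2001}.

For linear waves, the principle that regularity above a threshold implies smoothness at a horizon is familiar from the radial point estimates in \cite{V2013}, and is closely related to the red-shift effect \cite{DR2009}.
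Combining interpolation with a top order estimate whose growth rate does not depend on the order is an idea from the work on stable big bang formation, see \cite{FRS2023}.
The transport equation in Subsection \ref{subsec: transversal} is an interior counterpart of the recursions for transversal derivatives at a smooth horizon in \cite{PR2023,KP2021}.

\section{Geometry of the horizon}\label{sec: horizon}

The aim of this section is the following:

\begin{prop}\label{prop: defining function}
The horizon $\Hor$ is a totally geodesic lightlike hypersurface of class $C^3$.
There is a $C^3$ function $t$ near $\Hor$, positive in $M$, with $t|_\Hor=0$ and $\md t\neq0$, such that
\begin{equation}\label{eq: kappa}
	g(\n t,\n t)=-2\kappa t
\end{equation}
for a \emph{positive} $C^1$ function $\kappa$.
\end{prop}

We use standard causality theory, which is valid for $C^2$ metrics, see \cite[Ch.~6]{HE1973} and \cite{C2011}.
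The set $\Hor$ is an achronal Lipschitz hypersurface and $J^+(\Hor)\cap M=\emptyset$.
Every point of $\Hor$ is the future endpoint of a past inextendible lightlike geodesic in $\Hor$, called a generator.
Every past inextendible timelike curve starting on $\Hor$ meets $\Sigma$, and lies in $D^+(\Sigma)$ in between.
Note also that $\Ric=0$ along $\Hor$, by continuity.

Fix a complete, smooth, future directed timelike vector field $Z$ on $N$, and let $\Phi_y$ be the flow of $-Z$.
Flowing from $\Hor$ to $\Sigma$ defines a continuous injective map.
It is a homeomorphism, by invariance of domain and because $\Sigma$ is connected.
The flow segments between $\Hor$ and $\Sigma$ sweep out $D^+(\Sigma)\cup\Hor$.
Hence $\Sigma$ is compact and $D^+(\Sigma)$ has finite volume.

\subsection{The generators}

The first lemma is a Lorentzian version of the argument of Calabi and Yau for linear volume growth \cite{Y1976}.

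\begin{lemma}\label{le: length}
The lengths of the timelike curves in $D^+(\Sigma)$ are uniformly bounded.
\end{lemma}
\begin{proof}
Let $d$ be the Lorentzian distance of $M$.
It suffices to bound $\ell:=d(\Sigma,p)$ independently of $p\in D^+(\Sigma)$.
This distance is realized by a unit speed geodesic $\gamma$, starting orthogonally from $\Sigma$.
Since $\Sigma$ is compact, there are $\e,v>0$, independent of $p$, such that
\[
	\mathcal B:=I^+(\gamma(0))\cap I^-(\gamma(\e))
\]
is defined and has volume at least $v$.
Assume that $\ell>2\e$.
Then $\ell-\e\leq d(x,p)\leq\ell$ for all $x\in\mathcal B$.

Let $\mathcal S\subset T_pM$ be the set of initial velocities of the maximizing geodesics $[0,1]\to M$ from $p$ to the points of $\mathcal B$.
Then $\exp_p(\mathcal S)=\mathcal B$, and $\exp_p$ is injective on $r\mathcal S$ for $0<r<1$.
Since $\Ric=0$, the Raychaudhuri equation implies that the Jacobian of $\exp_p$ is non-increasing along maximizing radial segments.
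Therefore
\[
	\vol\big(\exp_p(r\mathcal S)\big)\geq r^{n+1}v .
\]
The set $\exp_p(r\mathcal S)$ is contained in $D^+(\Sigma)$, and $d(\cdot,p)$ takes values in $[r(\ell-\e),r\ell]$ on it.
These sets are thus disjoint for $r=(1-2\e/\ell)^j$, $j\geq 1$, and we get
\[
	\vol\big(D^+(\Sigma)\big)\geq v\sum_{j\geq1}(1-2\e/\ell)^{j(n+1)} .
\]
The right hand side tends to infinity with $\ell$, so $\ell$ is bounded.
\end{proof}

Part (a) of the next lemma, and the idea of pushing a generator into $M$, go back to \cite[Lem.~8.5.5]{HE1973}, see also \cite{M2014}.

\begin{lemma}\label{le: generators}
Let $\gamma$ be a lightlike geodesic contained in $\Hor$.
\begin{enumerate}
	\item[(a)] If $\gamma$ is past inextendible, then it is past complete.
	\item[(b)] $\gamma$ is not future complete.
\end{enumerate}
\end{lemma}
\begin{proof}
Parametrize $\gamma=\gamma(s)$ by $g(\gamma',Z)=-1$, and let $\lambda(s)$ be an increasing affine parameter.
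Then $\n_{\gamma'}\gamma'=-\kappa_0\gamma'$, where
\[
	\kappa_0=-\lambda''/\lambda'=-g(\gamma',\n_{\gamma'}Z).
\]
By compactness of $\Hor$, the vector $\gamma'$ is bounded and $|\kappa_0|\leq k_0$ for a constant $k_0$.

If (a) fails, then $s$ ranges over $(-\infty,0]$ and we may assume that $\inf\lambda=0$.
Then $\lambda'\to0$ along a sequence $s\to-\infty$, and integrating $\lambda''\leq k_0\lambda'$ gives $\lambda'\leq k_0\lambda$.
If (b) fails, we restrict to $s\geq0$ and assume that $\lambda(0)=\lambda'(0)=1$.
Then $\lambda'\leq1+k_0(\lambda-1)$.
In both cases, we have an interval on which $0<\lambda'/\lambda\leq1+k_0$ and $\log\lambda$ is unbounded.

For a large constant $A$, put
\[
	y:=\frac{\lambda'}{A\lambda},\qquad c(s):=\Phi_{y(s)}(\gamma(s))\in D^+(\Sigma).
\]
Then $y'+\kappa_0y=-Ay^2$ and $|y'|\leq(1+2k_0)y$.
Since $g$ is $C^2$, we have $\Phi_y^*g=g-y\Lie_Zg+O(y^2)$, and hence
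\[
	g(c',c')=(\Phi_y^*g)(\gamma'-y'Z,\gamma'-y'Z)=2y'+2\kappa_0y+O(y^2)=-2Ay^2+O(y^2),
\]
with implied constants independent of $A$.
For large $A$, we get $g(c',c')\leq-y^2$.
So $c$ is timelike, and its length is at least $\int y\,\md s=A^{-1}\int\md\log\lambda=\infty$.
This contradicts Lemma \ref{le: length}.
\end{proof}

\subsection{The regularity of the hypersurface}

\begin{lemma}\label{le: hypersurface}
$\Hor$ is a totally geodesic lightlike hypersurface of class $C^3$.
\end{lemma}
\begin{proof}
Near a point of $\Hor$, choose coordinates $(x^0,x^1,\dots,x^n)$ in which $\partial_0$ is future directed timelike and $(g^{ij})_{i,j\geq1}$ is positive definite.
Locally, $M=\{x^0<f(x)\}$ for a Lipschitz function $f$.
For a function $u(x)$, define
\[
	K:=\n(u-x^0),\qquad P[u]:=\partial_i\big(\sqrt{|g|}\,K^i\big)=\sqrt{|g|}\,g^{ij}\partial_i\partial_ju+F(x,u,\partial u),
\]
where the metric is evaluated on the graph of $u$.
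The function $F$ is $C^1$.
If the graph is a lightlike $C^2$ hypersurface, then $K$ is its generator with $g(K,\partial_0)=-1$, and $P[u]=\sqrt{|g|}\,\theta$, where $\theta$ is the expansion with respect to $K$.

\emph{Step 1: $f$ is semiconcave and $P[f]\leq0$.}
Let $\gamma$ be an affinely parametrized generator with $\gamma(0)=p$ and $g(\dot\gamma(0),\partial_0)=-1$.
By Lemma \ref{le: generators}, it is defined on $(-\infty,0]$.
It is achronal and therefore has no pair of conjugate points \cite[Prop.~4.5.12]{HE1973}.
The geodesic flow is $C^1$, so the future light cone of $\gamma(-r)$ is a $C^1$ hypersurface near $p$, with a $C^1$ normal field.
It is thus the graph of a $C^2$ function $f_r$.
Since $J^+(\Hor)\cap M=\emptyset$, we have $f_r\geq f$, with equality at $p$.

For a fixed small $r$, the Hessian of $f_r$ at $p$ is bounded locally uniformly in $p$.
Hence $f$ is semiconcave, and $P[f]$ is a measure with non-positive singular part.
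As $\Ric=0$ along $\gamma$, the Raychaudhuri equation gives $\theta\leq(n-1)/r$ for the cone at $p$.
At every point where $f$ is twice differentiable in the sense of Alexandrov, we conclude that
\[
	P[f]\leq P[f_r]\leq\sqrt{|g|}\,\frac{n-1}r
\]
for all $r>0$.
Thus $P[f]\leq0$ as a measure.

\emph{Step 2: $P[f]=0$.}
The graph of $f$ is tangent to the cones wherever $f$ is differentiable, so $K=\n(f-x^0)$ is tangent to $\Hor$ almost everywhere.
For a smooth function $\varphi$ supported in the chart, the divergence theorem gives
\[
	\int_M\Box\varphi\,\md\vol=-\int\sqrt{|g|}\,K^i\,\partial_i\big(\varphi(f(x),x)\big)\,\md x=\int\varphi(f(x),x)\,\md P[f],
\]
where $\Box:=\tr_g\n^2$.
Apply this to finitely many $\varphi\geq0$ whose sum equals $1$ near $\Hor$.
The gradient of the sum has compact support in $M$, so the left hand sides add up to zero.
By Step 1, $P[f]=0$.

\emph{Step 3: Regularity.}
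We now know that $g^{ij}\partial_i\partial_jf$ is bounded.
Together with semiconcavity, this gives $f\in C^{1,1}$.
Then $P[f]=0$ is a linear elliptic equation for $f$, with Lipschitz coefficients and Lipschitz right hand side, so $f\in C^2$ by \cite[Thm.~9.19]{GT2001}.
The expansion of $\Hor$ vanishes, and by the Raychaudhuri equation so does the shear.
Thus $\Hor$ is totally geodesic.
This expresses $\partial_i\partial_jf$ as a polynomial in $\partial f$ and the Christoffel symbols, which are $C^1$.
Hence $f\in C^3$.
\end{proof}

\subsection{The defining function}

\begin{proof}[Proof of Proposition \ref{prop: defining function}]
Define a $C^3$ function near $\Hor$ by $t_0(\Phi_y(p)):=y$, for $p\in\Hor$.
Then $U_0:=\n t_0|_\Hor$ is tangent to the generators, with $g(U_0,Z)=-1$ and $\n_{U_0}U_0=-\kappa_0U_0$.
Let $\phi_s$ be the flow of $U_0$ and put
\[
	\Theta(p,s):=\int_0^s\kappa_0(\phi_r(p))\,\md r .
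\]
By Lemma \ref{le: generators}(b), we have $\int_0^\infty e^{-\Theta(p,s)}\md s<\infty$ for every $p$.
So for every $p$ there is an $s>0$ with $\Theta(p,s)>1$, and by compactness we can always take $s\leq s_1$, for some fixed $s_1$.
Concatenating such segments gives $\Theta(p,s)\geq s/s_1-C$.
Choose $T$ with $\Theta(\cdot,T)>0$ and define $h:=\frac1T\int_0^T\Theta(\cdot,s)\,\md s$.
Then
\[
	\kappa_0+U_0h=\frac1T\,\Theta(\cdot,T)>0 .
\]
After a $C^1$-small change of $h$, we may assume that it is the restriction of a smooth function on $N$.
Put $t:=e^{-h}t_0$.
The $C^2$ function $g(\n t,\n t)$ vanishes on $\Hor$, so \eqref{eq: kappa} defines a $C^1$ function $\kappa$.
Taking the gradient of \eqref{eq: kappa} gives $\n_{\n t}\n t=-\kappa\n t$ along $\Hor$.
Since $\n t=e^{-h}U_0$ there, we conclude that $\kappa|_\Hor=e^{-h}(\kappa_0+U_0h)>0$.
\end{proof}

\section{Boundedness of the curvature derivatives}\label{sec: curvature}

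We work on a collar $\Omega:=\{0<t\leq t_*\}\subset M$, where $t_*\leq1$ is so small that $\overline\Omega=\Omega\cup\Hor$ is compact and $\kappa>0$ on $\overline\Omega$.
The symbols $O(\cdot)$ and $o(\cdot)$ refer to bounds which are uniform on $\Omega$ as $t\to0$.

\subsection{A null frame}

The plane spanned by $Z$ and $\n t$ contains two lightlike lines, one of which is transversal to $\Hor$.
Shrinking $t_*$, we obtain a future directed lightlike vector field $L$ on $\overline\Omega$ with $Lt=-1$.
By \eqref{eq: kappa}, the vector field
\[
	U:=\n t-\kappa tL
\]
is lightlike as well.
It is future directed, $g(U,L)=-1$, and $U$ is tangent to the generators along $\Hor$.
Let $E:=\{U,L\}^\perp$, with local orthonormal frame $e_2,\dots,e_n$.
All these fields are $C^2$ on $\overline\Omega$, and
\begin{equation}\label{eq: frame}
	Ut=-\kappa t,\qquad e_At=0,\qquad g^{-1}=-U\otimes L-L\otimes U+\sum_Ae_A\otimes e_A .
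\end{equation}
Let $|\cdot|$ denote the tensor norm for which $U,L,e_A$ are orthonormal.
It is equivalent to the norm given by any Riemannian metric on $N$.
The rest of this section is the proof of the following theorem:

\begin{thm}\label{thm: bounded}
For every $k\in\N_0$, the function $|\n^k\Rm|$ is bounded on $\Omega$.
\end{thm}

Let $D$ be the induced metric connection on $E$.
There are a one-form $\omega$ and $E$-valued one-forms $\chi,\chib$, all of class $C^1$ on $\overline\Omega$, such that
\begin{equation}\label{eq: connection}
\begin{aligned}
	\n_XU&=\omega(X)U+\chi(X),\\
	\n_XL&=-\omega(X)L+\chib(X),\\
	\n_Xe_A&=D_Xe_A+g(\chib(X),e_A)U+g(\chi(X),e_A)L .
\end{aligned}
\end{equation}
Since $\Hor$ is totally geodesic and $\n_UU=-\kappa U$ along $\Hor$, we have
\begin{equation}\label{eq: vanishing}
	\chi(U)=O(t),\qquad\chi(e_A)=O(t),\qquad\omega(U)=-\kappa+O(t).
\end{equation}

\begin{definition}
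For $0<\delta\leq\frac12$, let $b$ be the Riemannian metric on $\Omega$ with orthonormal frame
\[
	U,\qquad V:=tL,\qquad\tilde e_A:=t^\delta e_A .
\]
We write $|\cdot|_\delta$ for the corresponding norm on tensors.
\end{definition}

The following lemma is the reason for this choice.

\begin{lemma}\label{le: contraction}
Up to errors of size $O(t^\delta)$ in the norm $|\cdot|_\delta$, we have
\begin{align*}
	\n_Ub^{-1}&=-2\kappa\Big(U\otimes U+\delta\sum_A\tilde e_A\otimes\tilde e_A\Big),\\
	\n_Vb^{-1}&=-2\Big(V\otimes V+\delta\sum_A\tilde e_A\otimes\tilde e_A\Big),\\
	\n_{\tilde e_B}b^{-1}&=0 .
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{eq: connection},
\begin{align*}
	\n_XU&=\omega(X)U+\chi(X),\\
	\n_XV&=\Big(\frac{Xt}t-\omega(X)\Big)V+t\chib(X),\\
	\n_X\tilde e_A&=\delta\frac{Xt}t\,\tilde e_A+t^\delta D_Xe_A+t^\delta g(\chib(X),e_A)U+t^{\delta-1}g(\chi(X),e_A)V .
\end{align*}
The terms with $D$ are skew-symmetric and do not contribute to $\n_Xb^{-1}$.
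Let $X$ be one of $U,V,\tilde e_B$.
Then $|\chi(X)|=O(t)$ by \eqref{eq: vanishing}, and $|\chib(X)|=O(1)$.
So all terms with $\chi$ or $\chib$ have $|\cdot|_\delta$-norm $O(t^{1-\delta}+t^\delta)=O(t^\delta)$.
Finally, up to $O(t^\delta)$, the pair $(\omega(X),Xt/t)$ equals $(-\kappa,-\kappa)$, $(0,-1)$ and $(0,0)$, respectively.
\end{proof}

In particular, for all vectors $X$,
\begin{equation}\label{eq: b bounds}
	|\n b^{-1}|_\delta\leq C,\qquad|\md t|_\delta\leq Ct,\qquad|g^{-1}|_\delta\leq\frac Ct,\qquad|X|\leq|X|_\delta\leq\frac{|X|}t .
\end{equation}

\subsection{The energy estimate}

We regard $\Rm$ as a covariant tensor.
Since $\Ric=0$, the Bianchi identities and the Ricci identity give
\begin{equation}\label{eq: wave}
	\Box\n^k\Rm=\sum_{i=0}^k\n^i\Rm*\n^{k-i}\Rm .
\end{equation}
Each term on the right is a linear combination of tensors obtained from the tensor product by permuting indices and contracting two pairs of them with $g^{-1}$.

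\begin{prop}\label{prop: energy}
Let $0<\delta\leq\frac12$ and assume that
\begin{equation}\label{eq: smallness}
	|\Rm|_\delta=o(t).
\end{equation}
Then there is an $m_0$, independent of $k$, such that $|\n^k\Rm|_\delta=O(t^{-m_0})$ for all $k\in\N_0$.
\end{prop}

We first fix some notation.
Let $k\geq1$, and let $m\geq3$ be a number which will be chosen independently of $k$.
Choose a smooth non-decreasing function $\zeta_0$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.
For $0<4\rho<\tau\leq t_*$, put
\[
	\zeta:=\zeta_0(t/\rho)\big(1-\zeta_0(2t/\tau)\big),\qquad w:=\zeta^{2k}t^m,\qquad\md\nu:=t^{m+1}\md\vol .
\]
Then $\zeta$ has compact support in $M$, the function $t\zeta'$ is bounded independently of $\rho$ and $\tau$, and
\begin{equation}\label{eq: weight}
	w'\geq\frac{mw}t\quad\text{for }t\leq\frac\tau2 .
\end{equation}
Constants $c,C$ are independent of $k,m,\tau,\rho$.
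Constants $C_k$ may depend on $k$ and $m$, and constants $C_*$ also on $\tau$.
No constant depends on $\rho$.
Finally, let
\[
	\phi_j:=t^{-1}\n^j\Rm,\qquad a_0:=\sup_{t\leq\tau}|\phi_0|_\delta,\qquad a_j:=\big\|\zeta^j|\phi_j|_\delta\big\|_{L^{2k/j}(\nu)}\quad(1\leq j\leq k).
\]
By \eqref{eq: smallness}, $a_0\to0$ as $\tau\to0$.
The nonlinear terms are controlled by a weighted version of Hamilton's interpolation inequality \cite[Sec.~12]{H1982}:

\begin{lemma}\label{le: product}
For $0\leq i\leq k$, we have
\[
	\big\|\zeta^k|\phi_i|_\delta|\phi_{k-i}|_\delta\big\|_{L^2(\nu)}\leq C_k\,a_0(a_k+a_0).
\]
\end{lemma}
\begin{proof}
Let $1\leq j\leq k-1$ and $p:=2k/j>2$.
We have $\n\phi_{j-1}=\phi_j-t^{-1}\md t\otimes\phi_{j-1}$.
Integrate the divergence of the vector field
\[
	t^{m+1}\zeta^{2k}|\phi_j|_\delta^{p-2}\,b^{\alpha\beta}\big\langle\phi_{j-1},\phi_j(\partial_\beta,\cdot)\big\rangle_b\,\partial_\alpha .
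\]
By \eqref{eq: b bounds}, this gives
\[
	a_j^p\leq C_k\int|\phi_{j-1}|_\delta\Big(\zeta^{2k}|\phi_j|_\delta^{p-2}|\phi_{j+1}|_\delta+\zeta^{2k-1}|\phi_j|_\delta^{p-1}\Big)\md\nu .
\]
As $\nu(\Omega)\leq C$, H\"older's inequality implies that $a_j^2\leq C_ka_{j-1}(a_{j+1}+a_j)$.
The numbers $\bar a_j:=\max_{l\leq j}a_l$ therefore satisfy $\bar a_j^2\leq C_k\bar a_{j-1}\bar a_{j+1}$, and consequently
\[
	\bar a_j\leq C_k\,a_0^{1-j/k}\,\bar a_k^{j/k}.
\]
Using this with $j=k-1$ in $\bar a_k\leq a_k+\bar a_{k-1}$, we get $\bar a_k\leq C_k(a_k+a_0)$.
By H\"older's inequality, the norm in the statement is at most $a_ia_{k-i}\leq C_ka_0\bar a_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: energy}]
Let $\psi:=\n^k\Rm$, and let $B$ be the fiber metric induced by $b$ on covariant tensors of rank $k+4$.
By Lemma \ref{le: contraction}, the bilinear forms $\n_UB$ and $\n_VB$ are negative semidefinite up to errors of norm at most $C_kt^\delta$, and $\n_{\tilde e_A}B$ has norm at most $C_kt^\delta$.
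Define
\[
	\E:=|\n_U\psi|_\delta^2+|\n_V\psi|_\delta^2+t\sum_A|\n_{e_A}\psi|_\delta^2,\qquad I:=\int\frac wt\,\E\,\md\vol,
\]
and note that $a_k^2=\int\frac wt|\psi|_\delta^2\,\md\vol$.
In what follows, integrals over the compact set $\{\tau/2\leq t\leq\tau\}$, where \eqref{eq: weight} fails, are absorbed in $C_*$.

\emph{Step 1: A Hardy inequality.}
We have
\[
	\dv\big(w|\psi|_\delta^2L\big)=(-w'+w\,\dv L)|\psi|_\delta^2+\frac wt\Big(2B(\psi,\n_V\psi)+(\n_VB)(\psi,\psi)\Big).
\]
Integrating, we get $(m-C\tau-C_k\tau^\delta)a_k^2\leq C_*+2a_k\sqrt I$.
For small $\tau$, it follows that
\begin{equation}\label{eq: Hardy}
	a_k^2\leq I+C_* .
\end{equation}

\emph{Step 2: The energy identity.}
For a symmetric bilinear form $S$ on the fibers, let
\[
	Q[S]_{\alpha\beta}:=S(\n_\alpha\psi,\n_\beta\psi)-\frac12g_{\alpha\beta}\,S(\n^\gamma\psi,\n_\gamma\psi),\qquad Q:=Q[B].
\]
If $S$ is positive semidefinite, then $Q[S](X,X')\geq0$ for all future directed causal vectors $X,X'$.
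We use the multiplier $Y:=\n t=U+\kappa V$ and compute
\begin{equation}\label{eq: divergence}
\begin{aligned}
	\n^\alpha\big(wQ_{\alpha\beta}Y^\beta\big)
	={}&w'Q(Y,Y)+wQ^{\alpha\beta}\n_\alpha Y_\beta+w\,g^{\alpha\gamma}Q[\n_\gamma B](\partial_\alpha,Y)\\
	&+wB(\Box\psi,\n_Y\psi)+wB\big(\n^\alpha\psi,\Rm(\partial_\alpha,Y)\psi\big).
\end{aligned}
\end{equation}
To estimate the five terms, put $\hat e_A:=\sqrt t\,e_A$, so that $|\hat e_A|_\delta\leq1$ and
\[
	g^{-1}=t^{-1}\Big(-U\otimes V-V\otimes U+\sum_A\hat e_A\otimes\hat e_A\Big).
\]
In the frame $U,V,\hat e_A$, the components of $Q[S]$ are bounded by $C\|S\|\E$, where $\|S\|$ is the operator norm with respect to $B$.

For the first term, we have
\[
	Q(Y,Y)=|\n_U\psi|_\delta^2+\kappa^2|\n_V\psi|_\delta^2+\kappa t\sum_A|\n_{e_A}\psi|_\delta^2\geq c\,\E .
\]
The endomorphism $\n Y$ has bounded components in the frame $U,V,\hat e_A$.
This follows from the proof of Lemma \ref{le: contraction} with $\delta=\frac12$, since $\kappa$ is $C^1$.
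The second term is therefore bounded by $Cw\E/t$, with $C$ independent of $k$.
The third term equals
\[
	\frac wt\Big(Q[-\n_VB](U,Y)+Q[-\n_UB](V,Y)+\sum_AQ[\n_{\hat e_A}B](\hat e_A,Y)\Big)\geq-C_kt^\delta\,\frac wt\,\E .
\]
This is the decisive point: the part of this term which grows with $k$ and is not small has the same sign as the first term.
Finally, every contraction with $g^{-1}$ costs a factor $C/t$, by \eqref{eq: b bounds}.
By \eqref{eq: wave}, the last two terms are thus bounded by
\[
	C_kw\sqrt\E\,\sum_{i=0}^k|\phi_i|_\delta|\phi_{k-i}|_\delta .
\]

\emph{Step 3: Closing the estimate.}
We integrate \eqref{eq: divergence}.
Since $wt\,\md\vol=\zeta^{2k}\md\nu$, the Cauchy--Schwarz inequality and Lemma \ref{le: product} give
\[
	\big(cm-C-C_k\tau^\delta\big)I\leq C_*+C_k\,a_0(a_k+a_0)\sqrt I .
\]
Fix $m\geq 3$ with $cm\geq C+2$.
This choice does not depend on $k$.
Then choose $\tau$, depending on $k$, so small that \eqref{eq: Hardy} holds, $C_k\tau^\delta\leq1$ and $C_ka_0\leq\frac12$.
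It follows that $I\leq C_*$ and $a_k\leq C_*$.
Letting $\rho\to0$, we conclude that
\[
	t^{(m-1)/2}|\n^k\Rm|_\delta\in L^2(\Omega)
\]
for all $k\geq 1$.
For $k=0$, this holds by \eqref{eq: smallness}.

\emph{Step 4: Pointwise bounds.}
By \eqref{eq: b bounds}, we have almost everywhere
\[
	\big|\md\big(t^{l+1}|\n^k\Rm|_\delta\big)\big|\leq C_{k,l}\,t^l\big(|\n^k\Rm|_\delta+|\n^{k+1}\Rm|_\delta\big).
\]
So if $t^l|\n^k\Rm|_\delta\in L^p(\Omega)$ for all $k$, then $t^{l+1}|\n^k\Rm|_\delta\in W^{1,p}(\Omega)$ for all $k$.
The Sobolev embedding on the compact manifold $\overline\Omega$ takes us from $L^2$ to $L^\infty$ in a number of such steps which only depends on $n$.
\end{proof}

\subsection{The tangential derivatives}

We write $\n^i_{X_1,\dots,X_i}\psi:=(\n^i\psi)(X_1,\dots,X_i,\cdot)$.
Because $m_0$ does not depend on $k$, derivatives along vectors of bounded $b$-length are almost free:

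\begin{lemma}\label{le: interpolation}
Assume \eqref{eq: smallness}, and assume that $|\n^j\Rm|=O(t^{-\mu})$ for some $j\in\N_0$ and $\mu\geq0$.
Then for all $i\in\N$ and $\e>0$, there is a constant $C$ such that
\[
	\big|\n^i_{X_1,\dots,X_i}\n^j\Rm\big|\leq Ct^{-\mu-\e}|X_1|_\delta\cdots|X_i|_\delta .
\]
\end{lemma}
\begin{proof}
Let $T_i:=\n^i\n^j\Rm$, and let $\|\cdot\|$ be the norm which uses $|\cdot|_\delta$ in the first $i$ slots and $|\cdot|$ in the last $j+4$ slots.
Define
\[
	q_i:=\inf\big\{q\geq\mu\;:\;\|T_l\|=O(t^{-q})\text{ for all }l\leq i\big\}.
\]
This sequence is non-decreasing and $q_0=\mu$.
It is bounded, since $\|T_i\|=O(t^{-m_0-j-4})$ for all $i$, by Proposition \ref{prop: energy}.

Consider a geodesic of $g$ starting at a point $p$ with $t(p)\leq t_*/2$, whose initial velocity has $b$-length one.
By \eqref{eq: b bounds} and \eqref{eq: connection}, there is a uniform $s_0>0$ such that the geodesic exists on $[0,s_0]$, and such that $t$ and both norms of any parallel vector change by at most a factor $2$ on this interval.
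Taylor's formula in a parallel frame gives, for $i\geq1$ and $0<s\leq s_0$,
\[
	\|T_i\|(p)\leq C\big(s^{-1}\sup\|T_{i-1}\|+s\sup\|T_{i+1}\|\big),
\]
where the suprema are taken over $\{t(p)/2\leq t\leq2t(p)\}$.
Choosing $s=s_0\,t(p)^{(q_{i+1}-q_{i-1})/2}$, we get $2q_i\leq q_{i-1}+q_{i+1}$.
A bounded, non-decreasing, convex sequence is constant, so $q_i=\mu$ for all $i$.
\end{proof}

We now verify \eqref{eq: smallness}.
This is done in two steps, the first of which uses the continuity of the curvature at $\Hor$.

\begin{prop}\label{prop: smallness}
The condition \eqref{eq: smallness} holds for $\delta=\frac12$ and for $\delta=\frac25$.
\end{prop}
\begin{proof}
Since $g$ is $C^2$, the tensor $\Rm$ is continuous on $\overline\Omega$.
Let $\delta>\frac13$, and consider a non-zero component of $\Rm$ in the frame $U,V,\tilde e_A$.
At most two of its arguments are $U$.
If one argument is $V$, then the component is $O(t^{1+\delta})$.
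If three arguments lie in $E$, then it is $O(t^{3\delta})$.
Up to symmetries, the only remaining components are
\[
	\Rm(U,\tilde e_A,U,\tilde e_B)=t^{2\delta}\alpha(e_A,e_B),\qquad\alpha(e_A,e_B):=\Rm(U,e_A,U,e_B).
\]
It therefore suffices to show that $|\alpha|=o(t^{1-2\delta})$.

For $X,X'$ tangent to $\Hor$, we have $\n_XU=\omega(X)U$ and hence
\begin{equation}\label{eq: d omega}
	\Rm(X,X')U=\md\omega(X,X')\,U .
\end{equation}
Thus $\alpha|_\Hor=0$, which proves the claim for $\delta=\frac12$.

We may now apply Lemma \ref{le: interpolation} with $\delta=\frac12$ and $j=\mu=0$.
It shows that $|\n_U\Rm|$ and $|\n_{e_A}\Rm|$ are $O(t^{-1/2-\e})$.
The second Bianchi identity
\[
	(\n_L\Rm)(U,e_A,\cdot,\cdot)=-(\n_U\Rm)(e_A,L,\cdot,\cdot)-(\n_{e_A}\Rm)(L,U,\cdot,\cdot)
\]
and \eqref{eq: connection} then give $|D_L\alpha|=O(t^{-1/2-\e})$.
Integrating along $L$ up to $\Hor$, we get $|\alpha|=O(t^{1/2-\e})=o(t^{1/5})$.
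This is the claim for $\delta=\frac25$.
\end{proof}

\subsection{The transversal derivatives}\label{subsec: transversal}

\begin{prop}\label{prop: cost}
For all $j\in\N_0$, we have $|\n^j\Rm|=O(t^{-9j/10})$.
\end{prop}
\begin{proof}
The case $j=0$ is clear.
Assume that the estimate holds up to order $j$, and put $\psi:=\n^j\Rm$.
We call a quantity \emph{good} if it is $O(t^{-9(j+1)/10})$.
Lemma \ref{le: interpolation}, with $\delta=\frac25$ and $\e=\frac1{10}$, shows that
\begin{equation}\label{eq: good}
	|\n_U\psi|,\quad|\n_{e_A}\psi|,\quad|\n^2_{e_A,e_A}\psi|\quad\text{are good,}
\end{equation}
and that
\begin{equation}\label{eq: a priori}
	|\n_L\psi|=O\big(t^{-9j/10-11/10}\big).
\end{equation}

\emph{Step 1: Reduction to one component.}
Consider a component
\[
	(\n^{j+1}\Rm)(X_0,\dots,X_j;Y_1,\dots,Y_4)
\]
in the frame $U,L,e_A$.
Permuting the $X_i$ changes it by contractions of tensors $\n^i\Rm\otimes\n^{j-1-i}\Rm$, which are good.
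By \eqref{eq: good}, the component is therefore good unless all $X_i$ are equal to $L$.
Assume that they are.
Since $\Rm$ is divergence free, we have
\[
	(\n_L\Rm)(U,\cdot,\cdot,\cdot)=-(\n_U\Rm)(L,\cdot,\cdot,\cdot)+\sum_A(\n_{e_A}\Rm)(e_A,\cdot,\cdot,\cdot),
\]
and the same relation holds between the last derivative slot and the first curvature slot of $\n^{j+1}\Rm$.
So the component is good if some $Y_i$ equals $U$.
In the same way, the second Bianchi identity shows that it is good if $Y_1,Y_2\in E$ or $Y_3,Y_4\in E$.
Up to symmetries, it only remains to estimate the section $\beta$ of $E^*\otimes E^*$ given by
\[
	\beta(e_A,e_B):=(\n^{j+1}\Rm)(L,\dots,L;L,e_A,L,e_B).
\]

\emph{Step 2: The transport equation.}
By \eqref{eq: frame} and the Ricci identity,
\[
	2\n^2_{U,L}\psi=\sum_A\n^2_{e_A,e_A}\psi-\Box\psi-\Rm(L,U)\psi .
\]
The right hand side is good, by \eqref{eq: good}, \eqref{eq: wave} and the induction assumption.
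Now differentiate the definition of $\beta$ along $U$, using \eqref{eq: connection}.
The vector $L$ occurs $j+3$ times, and
\[
	\n_UL=(\kappa+O(t))L+\chib(U).
\]
The terms in which an $L$ is replaced by $\chib(U)\in E$, or in which $e_A$ or $e_B$ is replaced by a multiple of $U$, are good by Step 1.
The terms in which $e_A$ or $e_B$ is replaced by a multiple of $L$ vanish.
Moreover, $t|\beta|$ is good by \eqref{eq: a priori}.
We conclude that $D_U\beta-(j+3)\kappa\beta$ is good.
Since $Ut=-\kappa t$, this means that
\[
	\big|D_U\big(t^{j+3}\beta\big)\big|\leq Ct^{j+3-9(j+1)/10}.
\]
Along the future directed integral curves of $U$, the function $t$ decreases to $0$, and $t^{j+3}|\beta|\to0$ by \eqref{eq: a priori}.
Integrating along these curves, we get
\[
	t^{j+3}|\beta|\leq C\int_0^tr^{j+3-9(j+1)/10}\,\frac{\md r}r\leq Ct^{j+3-9(j+1)/10}.
\]
Hence $\beta$ is good, which completes the induction.
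\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: bounded}]
By \eqref{eq: connection}, we have $|L|\n^i\Rm||\leq C_i|\n^i\Rm|+|\n^{i+1}\Rm|$.
Assume that $|\n^{i+1}\Rm|=O(t^{-\mu})$, and integrate along $L$, starting from $\{t=t_*\}$.
Gr\"onwall's inequality shows that $|\n^i\Rm|=O(t^{1-\mu})$ if $\mu>1$, and that $|\n^i\Rm|$ is bounded if $\mu<1$.
Given $k$, choose $l\in\N$ with $\frac9{10}(k+l)\leq l-\frac12$.
By Proposition \ref{prop: cost}, we have $|\n^{k+l}\Rm|=O(t^{-(l-1/2)})$.
After $l$ integrations, we find that $|\n^k\Rm|$ is bounded.
\end{proof}

\section{Smoothness and symmetry}\label{sec: symmetry}

\subsection{Proof of smoothness}

The coordinates of $N$ need not be adapted to the metric, so we construct new ones by shooting geodesics from a smooth hypersurface in $M$.

\begin{proof}[Proof of Theorem \ref{thm: smoothness}]
The first assertion is Lemma \ref{le: hypersurface}.

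\emph{Step 1: The coordinates.}
For small $r_0>0$, the map $(r,x)\mapsto\exp_x(rL)$ is a $C^1$ embedding of $[-r_0,r_0]\times\Hor$ into $N$, and $t$ has derivative at most $-\frac12$ with respect to $r$.
Embeddings and strict derivative bounds are stable under $C^1$-small changes of the initial hypersurface and the initial vector field.
The level sets of $t$ converge to $\Hor$ in $C^1$, and they can be approximated by hypersurfaces which are smooth in $M$.
We thus find a smooth closed hypersurface $S\subset\Omega$ and a smooth vector field $X$ along $S$ such that
\[
	\Psi:[-r_0,r_0]\times S\to N,\qquad\Psi(r,x):=\exp_x(rX),
\]
is a $C^1$ embedding, and such that $\Psi(\cdot,x)$ crosses $\Hor$ exactly once, transversally, at a parameter $\varrho(x)\in(0,r_0)$.
The function $\varrho$ is $C^1$, and $\Psi$ maps its graph onto the connected manifold $\Hor$.
On $G:=\{0\leq r<\varrho(x)\}$, the map $\Psi$ is a smooth embedding into $\Omega$.

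\emph{Step 2: All derivatives of $\Psi^*g$ are bounded on $G$.}
Take a local smooth orthonormal frame along $S$ and parallel transport it along the geodesics.
The resulting frame is bounded with respect to $|\cdot|$.
By Theorem \ref{thm: bounded}, the components $T^{(k)}$ of $\n^k\Rm$ in this frame are bounded.
Let $\vartheta^a$ be the dual coframe and $\varpi^a{}_b$ the connection forms, in coordinates $(r,x^i)$.
Then $\vartheta^a(\partial_r)=X^a(x)$ and $\varpi^a{}_b(\partial_r)=0$, and the structure equations give the linear system
\begin{equation}\label{eq: structure}
	\partial_r\vartheta^a_i=\partial_iX^a+\varpi_i{}^a{}_bX^b,\qquad\partial_r\varpi_i{}^a{}_b=\Rm^a{}_{bcd}X^c\vartheta^d_i,
\end{equation}
with smooth data at $r=0$.
By Gr\"onwall's inequality, $\vartheta$ and $\varpi$ are bounded.
Assume that their derivatives up to order $l-1$ are bounded.
The coordinate derivatives of $T^{(k)}$ are linear combinations of products $\vartheta\,T^{(k+1)}$ and $\varpi\,T^{(k)}$, so all $T^{(k)}$ have bounded derivatives up to order $l$.
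Differentiating \eqref{eq: structure} and applying Gr\"onwall's inequality again, we bound the derivatives of $\vartheta$ and $\varpi$ of order $l$.
The claim follows by induction, since $\Psi^*g$ is quadratic in $\vartheta$ with constant coefficients.

\emph{Step 3: The boundary is smooth.}
As $G$ is a Lipschitz domain, $\Psi^*g|_G$ extends to a smooth symmetric tensor $\hat g$ on $\R\times S$, see \cite[Ch.~VI]{S1970}.
By continuity, $\hat g=\Psi^*g$ on $\overline G$, so $\hat g$ is Lorentzian near $\overline G$.
On $G$, the isometry $\Psi$ satisfies
\[
	\partial_\mu\partial_\nu\Psi^a=\hat\Gamma^\lambda_{\mu\nu}\,\partial_\lambda\Psi^a-\Gamma^a_{bc}(\Psi)\,\partial_\mu\Psi^b\partial_\nu\Psi^c .
\]
Since $\Gamma$ is $C^1$, it follows that $\Psi$ is $C^2$, and then $C^3$, up to the boundary.
The graph of $\varrho$ is therefore a totally geodesic $C^3$ hypersurface for $\hat g$.
This expresses $\partial_i\partial_j\varrho$ as a smooth function of $(x,\varrho,\partial\varrho)$, so $\varrho$ is smooth.
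The restriction of $\Psi$ to $\{0<r\leq\varrho(x)\}$ now provides the required smooth structure near $\Hor$.
\end{proof}

\subsection{Proof of symmetry}

We recall two results for smooth horizons, in the form in which we use them.
Neither of them requires the vacuum equation beyond the horizon.

\begin{thm}[Petersen--R\'acz, Petersen]\label{thm: PR}
Let $\Hor$ be a Cauchy horizon of a closed acausal hypersurface $\Sigma$ in a smooth spacetime.
Assume that $\Hor$ is compact, smooth and totally geodesic, and that it has a smooth nowhere vanishing lightlike tangent vector field $W_0$ such that $\n_{W_0}W_0$ is a non-zero constant multiple of $W_0$.
\begin{enumerate}
	\item[(a)] If $\Ric$ vanishes to infinite order at $\Hor$, then $W_0$ extends to a smooth vector field $W_1$ on $\Hor\cup D(\Sigma)$ such that $\Lie_{W_1}g$ vanishes to infinite order at $\Hor$.
	\item[(b)] Let $\mathcal P$ be a linear wave operator on a vector bundle, and let $u_1$ be a smooth section over $\Hor\cup D(\Sigma)$ such that $\mathcal Pu_1$ vanishes to infinite order at $\Hor$.
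	Then there is a unique smooth section $u$ over $\Hor\cup D(\Sigma)$ such that $\mathcal Pu=0$ and $u-u_1$ vanishes to infinite order at $\Hor$.
\end{enumerate}
\end{thm}

\noindent
Part (a) is \cite[Thm.~1.1 and Sec.~2.1]{PR2023}, and part (b) is a special case of \cite[Thm.~1.6]{P2021a}.

\begin{proof}[Proof of Theorem \ref{thm: symmetry}]
By Theorem \ref{thm: smoothness}, we can attach a collar to $M\cup\Hor$ and obtain a smooth spacetime $\hat N$, in which $\Ric$ vanishes to infinite order at $\Hor$.
No future directed causal curve runs from $\Hor$ into $M$, and the generators never leave $\Hor$.
Hence $\Sigma$ is acausal in $\hat N$, with $D(\Sigma)=M$ and $H^+(\Sigma)=\Hor$.

We first normalize the surface gravity.
This could be quoted from \cite{BR2021,GM2022}, but it is short in our situation.
Approximating $U|_\Hor$ in $C^1$, we may assume that it is smooth, with $\n_XU=\omega(X)U$ for $X\in T\Hor$ and $\kappa:=-\omega(U)>0$.
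By \eqref{eq: frame} and \eqref{eq: d omega}, the equation $\Ric(U,X)=0$ for $X\in T\Hor$ says that $\md\omega(U,\cdot)=0$.
The vector field $\tilde U:=U/\kappa$ satisfies $\omega(\tilde U)=-1$, and hence $\Lie_{\tilde U}\omega=0$.
It also preserves $g|_{T\Hor}$, since $\Hor$ is totally geodesic.
It is therefore a Killing vector field of the Riemannian metric
\[
	\sigma:=g|_{T\Hor}+\omega\otimes\omega
\]
on $\Hor$, cf.\ \cite{P2021b} and \cite[Sec.~1.1]{KP2021}.
Its flow $\tilde\phi_s$ consists of isometries of $\sigma$, so the positive function
\[
	v:=\int_0^\infty e^{-s}\,\frac1{\kappa\circ\tilde\phi_s}\,\md s
\]
is smooth.
It satisfies $Uv=\kappa v-1$, so $W_0:=vU$ satisfies $\n_{W_0}W_0=-W_0$.

We conclude as in \cite{PR2023}.
Let $W_1$ be given by Theorem \ref{thm: PR}(a).
Since $\Ric=0$ on $M\cup\Hor$, we have
\[
	\Box W_1=\dv\Big(\Lie_{W_1}g-\frac12\tr_g(\Lie_{W_1}g)\,g\Big)^\sharp,
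\]
which vanishes to infinite order at $\Hor$.
Theorem \ref{thm: PR}(b) gives a vector field $W$ with $\Box W=0$, which agrees with $W_1$ to infinite order at $\Hor$.
Then $\Lie_Wg$ vanishes to infinite order at $\Hor$ and satisfies $\Box_L\Lie_Wg=\Lie_{\Box W}g=0$, where $\Box_L$ is the Lichnerowicz wave operator.
By the uniqueness in Theorem \ref{thm: PR}(b), we get $\Lie_Wg=0$.
Moreover, $W|_\Hor=W_0$.

Finally, the closure of the flow of $\tilde U$ in the isometry group of $(\Hor,\sigma)$ is a torus.
Any circle subgroup whose generator is sufficiently close to $\tilde U$ acts without fixed points.
The flow of $Z$ defines a $C^3$ diffeomorphism between $\Hor$ and $\Sigma$, so these compact manifolds are diffeomorphic, and the last assertion follows.
\end{proof}

\end{document}
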